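\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\ls}{\leqslant}
\newcommand{\gs}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\negl}{\mathrm{negl}}

\begin{document}

\title[Higher additive energies and Poissonian statistics]{Higher Additive Energies and the Poissonian Statistics of Dilated Integer Sequences}
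\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A power saving in the additive energy of an integer sequence $(a_n)$ is known to give Poissonian pair correlations of $(a_n\alpha)$ for almost all $\alpha$. We prove criteria of this kind for the gap distribution and for the correlations of every order, with no assumption on the spacing or regularity of the sequence. If the higher additive energies save arbitrarily large powers of $N$, then the gaps are exponentially distributed for almost all $\alpha$. If $(a_n)$ is a $\Lambda(2r)$ set with $r=r(k)$, then the $k$-th order correlations are Poissonian for almost all $\alpha$. The first criterion comes from a structure theorem. Given a power saving in the usual energy, almost sure Poissonian behaviour can fail only if, for infinitely many $N$, some progression of bounded rank and polynomial size contains $N^{1-o(1)}$ of the first $N$ terms.
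\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main results}
For a sequence $(x_n)_{n\in\bN}$ of real numbers modulo $1$, an integer $k\gs2$ and $f\in C_c(\bR^{k-1})$, put
\[
R_k(f,N)=\frac1N\sum_{\substack{i_1,\dots,i_k\ls N\\ \text{distinct}}} f\big(N(\!(x_{i_1}-x_{i_2})\!),\dots,N(\!(x_{i_1}-x_{i_k})\!)\big),
\]
where $(\!(x)\!)$ is the representative of $x$ in $(-\frac12,\frac12]$. The sequence has \emph{Poissonian $k$-th order correlations} when $R_k(f,N)\to\int f$ for all such $f$.

A second way to compare $(x_n)$ with random points is to look through a randomly placed window. For a finite union $U\subseteq\bR$ of bounded intervals, let
\[
V(U,N)=\lambda\big\{t\in[0,1]:\ x_n-t\notin U/N \ (\mathrm{mod}\ 1)\text{ for all } n\ls N\big\}.
\]
The sequence has \emph{Poissonian local statistics} when $V(U,N)\to e^{-\lambda(U)}$ for all $U$. By a theorem of Kallenberg \cite{ka}, this says that for uniformly random $t$ the points $N(\!(x_n-t)\!)$, $n\ls N$, converge in distribution to the Poisson process of intensity $1$. If $\mathcal G(s,N)$ is the proportion of the gaps between $x_1,\dots,x_N$ on the circle that exceed $s/N$, then
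\begin{equation}\label{gaps}
V([0,s],N)=\int_s^\infty \mathcal G(\sigma,N)\,\mathrm d\sigma .
\end{equation}
As $\mathcal G$ is monotone in $s$, Poissonian local statistics give \emph{exponential gaps}: $\mathcal G(s,N)\to e^{-s}$.

We work in the metric setting. A sequence $\cA=(a_n)_{n\in\bN}$ of distinct integers is fixed, and $x_n=a_n\alpha$ for Lebesgue almost all $\alpha$. Motivated by the Berry--Tabor conjecture, Rudnick, Sarnak and Zaharescu \cite{rs,rsz} predicted Poissonian behaviour for $a_n=n^d$ with $d\gs2$. For $a_n=n$, in contrast, there are at most three gap lengths. The basic problem is to find the property of $\cA$ that makes the difference.

For pair correlations the answer is additive. Write $\cA_N=\{a_1,\dots,a_N\}$, and for a finite set $B$ let
\[
E_r(B)=\#\{(b_1,\dots,b_{2r})\in B^{2r}: b_1+\dots+b_r=b_{r+1}+\dots+b_{2r}\},\qquad E(B)=E_2(B).
\]
Aistleitner, Larcher and Lewko \cite{all} proved the following criterion, later refined in \cite{bw}.

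\medskip
\noindent{\bf Theorem A.} {\it If $E(\cA_N)=\cO(N^{3-\delta})$ for some $\delta>0$, then $(a_n\alpha)$ has Poissonian pair correlations for almost all $\alpha$.}
\medskip

Hauke and Zafeiropoulos \cite{hz} took up the role of additive energy for $k\gs3$. Their metric results are negative ones: for instance, energy of order $N^3$ destroys Poissonian triple correlations on a set of positive measure. The positive results in the literature concern particular sequences. The two closest to our work are due to Rudnick and Zaharescu \cite{rz} and to Lutsko, Rome and Technau \cite{lrt} respectively.

\medskip
\noindent{\bf Theorem B.} {\it If $\liminf a_{n+1}/a_n>1$, then for almost all $\alpha$ the sequence $(a_n\alpha)$ has Poissonian correlations of all orders, and hence exponential gaps.}

\medskip
\noindent{\bf Theorem C.} {\it If $k\gs 3$ and $d>(2k)^{4k}$, then $(n^d\alpha)$ has Poissonian $k$-th order correlations for almost all $\alpha$.}
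\medskip

Theorem B uses exponential growth and Theorem C uses the determinant method. Real lacunary sequences are treated in \cite{cy}, and other special families in \cite{abty,lt,ty}. We know of no published analogue of Theorem A for the gap distribution or for correlations of higher order. Our main results provide both.

\begin{theorem}\label{thm-gaps}
Assume that for every $K>0$ there is an $r\gs 2$ with
\[
E_r(\cA_N)=\cO(N^{2r-K}).
\]
Then for almost all $\alpha$ the sequence $(a_n\alpha)$ has Poissonian local statistics. In particular, it has exponential gaps.
\end{theorem}

The trivial bounds are $N^r\ls E_r(\cA_N)\ls N^{2r-1}$, so the saving $K$ may grow arbitrarily slowly with $r$.

\begin{theorem}\label{thm-corr}
For every $k\gs2$ there is an $r=r(k)$ with the following property. If
\begin{equation}\label{hered}
E_r(B)=\cO(|B|^r)\qquad\text{uniformly for all finite } B\subseteq\cA,
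\end{equation}
then $(a_n\alpha)$ has Poissonian $k$-th order correlations for almost all $\alpha$.
\end{theorem}

We deduce these theorems from two stronger statements, which identify the possible obstruction. Given integers $N$ and $C\gs1$, a \emph{$C$-progression} is a set
\[
P=\{u_1g_1+\dots+u_dg_d:\ u_i\in\bZ,\ |u_i|\ls N^C\},\qquad 0\ls d\ls C,\quad g_1,\dots,g_d\in\bQ .
\]
The generators $g_i$ may have any size. For a set $A$ of $N$ integers, let $M_C(A)$ be the largest number of its elements in one $C$-progression.

\begin{theorem}\label{main1}
Let $\delta,\eps>0$ and let $U$ be a finite union of bounded intervals. There is a $C=C(\delta,\eps,U)$ with the following property. If $E(\cA_N)=\cO(N^{3-\delta})$ and $M_C(\cA_N)=\cO(N^{1-c})$ for some $c>0$, then for almost all $\alpha$ the sequence $(a_n\alpha)$ satisfies
\[
\limsup_{N\to\infty}\big|V(U,N)-e^{-\lambda(U)}\big|\ls\eps .
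\]
\end{theorem}

\begin{theorem}\label{main2}
Let $\delta>0$ and $k\gs2$. There is a $C=C(\delta,k)$ with the following property. If $E(\cA_N)=\cO(N^{3-\delta})$ and $M_C(\cA_N)=\cO(N^{1/C})$, then $(a_n\alpha)$ has Poissonian $k$-th order correlations for almost all $\alpha$.
\end{theorem}

Theorem \ref{main1} cannot be proved by computing the mean and variance of $R_k$. Even when $E_r(\cA_N)=\cO_r(N^r)$ for every $r$, the mean of $R_6$ can be unbounded (see the end of Section \ref{sec-kakeya}). We instead split $\cA_N$ into two kinds of parts. On the first kind, an entropy argument shows that the points in a window rarely satisfy a small linear relation. On the second kind such relations may be plentiful. There the elements have rational coordinates with large and nearly coprime denominators, and this makes them conditionally independent.

Our passage from second moments to almost sure statements is the standard one of \cite{rs,rz}. The chains in Lemma \ref{chain} are modelled on the chain counting of Katz and Tao \cite{kt} and on the entropy proof of Sidorenko's inequality for paths.

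\subsection{Some consequences of the main results}
Under the hypothesis of Theorem A alone, we obtain a dichotomy.

\begin{corollary}\label{dich}
Let $E(\cA_N)=\cO(N^{3-\delta})$ for some $\delta>0$. Then at least one of the following holds.
\begin{itemize}
\item[(i)] The sequence $(a_n\alpha)$ has Poissonian local statistics for almost all $\alpha$.
\item[(ii)] There is a $C$ such that $M_C(\cA_N)=N^{1-o(1)}$ along an infinite sequence of $N$.
\end{itemize}
\end{corollary}

Sequences of polynomial growth satisfy (ii), and (ii) says that $\cA$ resembles such a sequence in suitable coordinates. We do not decide whether (i) holds in that case. In particular, we do not prove the conjecture of \cite{rs,rsz} for any fixed degree $d$. Theorem \ref{main1} does give an approximate form of it for all polynomials of large degree, also along the primes. For the monomials $n^d$ this was shown in \cite{lrt}.

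\begin{corollary}\label{poly}
Let $s,\eps>0$. There is a $d_0$ such that, for every $P\in\bZ[X]$ of degree at least $d_0$ and every increasing sequence of integers $m_n=n^{1+o(1)}$, the sequence $(P(m_n)\alpha)$ satisfies $\limsup_{N}|\mathcal G(s,N)-e^{-s}|\ls\eps$ for almost all $\alpha$.
\end{corollary}

Convexity of all orders is enough for the exact limit. Write $\Delta a_n=a_{n+1}-a_n$.

\begin{corollary}\label{convex}
Suppose that for each $j\gs1$ we have $\Delta^ja_n>0$ for all $n\gs n_0(j)$. Then $(a_n\alpha)$ has Poissonian local statistics for almost all $\alpha$.
\end{corollary}

Condition \eqref{hered} holds for every $\Lambda(2r)$ set in the sense of Rudin \cite{ru}. It holds in particular when the number of representations of an integer as a sum of $r$ terms of $\cA$ is bounded. The greedy algorithm produces such a sequence with $a_n=\cO(n^{2r-1})$, so Theorem \ref{thm-corr} applies to sequences of polynomial growth that have no algebraic structure. The Sidon sets of harmonic analysis, which include the lacunary sequences, are $\Lambda(p)$ sets for every $p$ \cite{ru}. So Theorem \ref{thm-corr} extends Theorem B to all Sidon sets, listed in any order. We do not recover Theorem C, since we cannot verify \eqref{hered} for $d$-th powers.

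\subsection{Correlations and the arithmetic Kakeya problem}
Theorem \ref{thm-gaps} involves only the sets $\cA_N$, whereas Theorem \ref{thm-corr} involves all their subsets. Our last result explains the difference. Let $F_L(D)$ be the least size of a set of integers that contains an $L$-term arithmetic progression of each common difference $1,\dots,D$. In connection with the Kakeya problem, Bourgain considered the statement
\begin{equation}\label{kak}
F_{\lceil D^\eta\rceil}(D)\gs D^{1-o(1)}\qquad\text{for every fixed }\eta>0;
\end{equation}
see \cite[Section 1]{gr}. As far as we know it is open. Any version of Theorem \ref{thm-corr} that assumed \eqref{hered} only for $B=\cA_N$ would prove it.

\begin{theorem}\label{thm-kakeya}
If \eqref{kak} is false, then there are a sequence $\cA$ and a $k_0$ such that $E_r(\cA_N)=\cO_r(N^r)$ for every $r$, while for almost all $\alpha$ the sequence $(a_n\alpha)$ has Poissonian correlations of no order $k\gs k_0$.
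\end{theorem}

\subsection{Notation}
We write $\lambda$ for Lebesgue measure, $|\cdot|$ for the maximum norm of a vector, $\|x\|$ for the distance from $x$ to $\bZ$, and $e(x)=e^{2\pi ix}$. The symbols $X\ll Y$ and $X=\cO(Y)$ mean the same thing.

In Sections 2--4, $N$ tends to infinity along some sequence and $A=A(N)$ is a set of $N$ integers. Sets and measures may depend on $N$, while $k,C,D,c,\delta,\eps,\theta$ do not. A quantity is \emph{negligible}, written $\negl$, if it is $\cO(N^{-\kappa})$ for some fixed $\kappa>0$. Thus $N^{o(1)}\cdot\negl=\negl$, and a non-negative quantity that is not negligible is at least $N^{-o(1)}$ along a subsequence. To show that a quantity is negligible, it therefore suffices to do so along some subsequence of any given subsequence. We often use the divisor bound $\tau(n)=N^{o(1)}$ for $n\ls N^{\cO(1)}$.

\subsection{Directions for Further Research}
We mention three questions.

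$\bullet$ Does the hypothesis of Theorem A already imply Poissonian local statistics for almost all $\alpha$? By Corollary \ref{dich}, only the sequences in case (ii) remain.

$\bullet$ Does Corollary \ref{dich} remain true if (ii) asks for a positive proportion of $\cA_N$ in a $C$-progression?

$\bullet$ We obtain $r(k)$ by a compactness argument and give no explicit value. Can it be taken linear in $k$?

\section{Properties of progressions and linear relations}

\subsection{Generic sets and spread sets}
A \emph{$C$-hull} is a set of the form
\[
\{x\in\bQ:\ qx\in P\text{ for some integer }1\ls q\ls N^C\},
\]
where $P$ is a $C$-progression. We call $G\subseteq A$ \emph{$C$-generic} if the largest number of its elements in one $C$-hull is $N\cdot\negl$.

Suppose that $G$ is $C$-generic, $g\in\bQ^d$ and $j+d\ls C$. Then
\begin{equation}\label{fewrel}
\#\Big\{(a_1,\dots,a_j)\in G^j:\ \begin{array}{l}h_1a_1+\dots+h_ja_j+u\cdot g=0\text{ for some integer}\\ \text{vectors }h\ne0\text{ and }u\text{ with }|h|,|u|\ls N^C\end{array}\Big\}=N^j\cdot\negl .
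\end{equation}
Indeed, if $h_i\neq0$, then $a_i$ lies in the $C$-hull generated by the other coordinates and $g$.

We call $B\subseteq A$ \emph{$(C,\theta)$-spread} if there are $d\ls C$, $g\in\bQ^d$ and vectors $x_a\in\bQ^d$ $(a\in B)$ with the following properties. First, $a=x_a\cdot g$ and $|x_a|\ls N^C$. Second, the least common denominator $b(a)$ of the entries of $x_a$ is at most $N^C$. Third,
\begin{equation}\label{spread}
\max_{q>N^\theta}\#\{a\in B:\ q\mid b(a)\}=N\cdot\negl .
\end{equation}
By \eqref{spread} and the divisor bound, uniformly in $a'\in B$,
\begin{equation}\label{gcd}
\#\{a\in B:\ \gcd(b(a),b(a'))>N^\theta\}=N\cdot\negl .
\end{equation}

Every set of integers can be divided into parts of these two kinds and a small remainder.

\begin{lemma}\label{decomp}
Let $\eps>0$ and let $\Phi:\bN\to\bN$ satisfy $\Phi(C)\gs C$. There is a $C^*=C^*(\eps,\Phi)$ with the following property. Let $\theta>0$ and let $\rho$ be a probability measure on $A$. Along a subsequence there are $C\ls C^*$ and a partition
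\[
A=J\cup G\cup B_1\cup\dots\cup B_m,\qquad m\ls N^{o(1)},
\]
such that $\rho(J)\ls4\eps$, the set $G$ is $\Phi(C)$-generic, and the $B_i$ are $(C,\theta)$-spread, with \eqref{spread} holding uniformly in $i$.
\end{lemma}

\begin{proof}
For $D\in\bN$ and rational $\zeta>0$, consider the largest $\rho$-measure of a union of at most $N^\zeta$ $D$-hulls. Along a diagonal subsequence these numbers converge, to $p(D,\zeta)$ say. Then $p(D)=\inf_\zeta p(D,\zeta)$ is non-decreasing and lies in $[0,1]$. Put $D_0=1$ and $D_{i+1}=\Phi(2D_i)$. For some $i\ls1/\eps$ we have $p(D_{i+1})\ls p(D_i)+\eps$. We set
\[
D=D_i,\qquad C=2D,\qquad D'=\Phi(C),\qquad C^*=2D_{\lfloor1/\eps\rfloor}.
\]

Letting $\zeta\to0$ slowly, we find $A'\subseteq A$ that is covered by $N^{o(1)}$ $D$-hulls and has $\rho(A')\gs p(D)-o(1)$. Now fix $\zeta$ with $p(D',2\zeta)\ls p(D')+\eps$. Starting from $A\setminus A'$, as long as some $D'$-hull contains at least $N^{1-\zeta}$ of the remaining elements, move those elements to $J$. This stops after at most $N^\zeta$ steps and leaves a $D'$-generic set $G$. Together with $A'$, the moved elements are covered by at most $N^{2\zeta}$ $D'$-hulls. Their measure is therefore at most $2\eps+o(1)$.

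It remains to divide $A'$. Assign each $a\in A'$ to one of the covering hulls, with index $i(a)$. This gives $a$ a coordinate vector $x_a$ with $|x_a|\ls N^D$ and denominator $b(a)\ls N^D$. Call a pair $(i,q)$ \emph{$\xi$-popular} if $q=1$, or if at least $N^{1-\xi}$ elements $a\in A'$ have $i(a)=i$ and $q\mid b(a)$. By the divisor bound there are at most $N^{\xi+o(1)}$ such pairs. Let $q_\xi(a)$ be the largest $q\mid b(a)$ for which $(i(a),q)$ is $\xi$-popular, and put
\[
\psi_N(\xi)=\sum_{a\in A'}\rho(a)\frac{\log q_\xi(a)}{\log N}\in[0,D].
\]
Note that $q_\xi(a)$ is non-decreasing in $\xi$. Along a further subsequence, $\psi_N(\xi)\to\psi(\xi)$ for all rational $\xi>0$. Let $\psi_0=\inf\psi$. Choose $\xi_N\to0$ so slowly that $\psi_N(\xi_N)\gs\psi_0-o(1)$, and fix $\xi$ with $\psi(\xi)<\psi_0+\eps\theta$. By Markov's inequality, for large $N$ the elements with $q_\xi(a)>N^\theta q_{\xi_N}(a)$ have measure at most $\eps$. We move them to $J$.

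Divide the rest of $A'$ according to the value $(i,q)$ of $(i(a),q_{\xi_N}(a))$. There are at most $N^{o(1)}$ parts. On the part labelled $(i,q)$, replace $x_a$ by $qx_a$ and the generators $g$ by $g/q$. The new denominators are $b(a)/q$. Suppose that some $q'>N^\theta$ divided $b(a)/q$ for at least $N^{1-\xi}$ elements of the part. Then $(i,qq')$ would be $\xi$-popular, and these elements would have been moved to $J$. So each part is $(C,\theta)$-spread, with the bound $N^{1-\xi}$ in \eqref{spread}.
\end{proof}

We shall need common coordinates for several spread sets. Put $\Psi_k(D)=(k+2)D+7$.

\begin{lemma}\label{coord}
For all $k,C\in\bN$ there is a $C'=C'(k,C)$ with the following property. Let $B\subseteq A$ be a union of at most $k$ sets that are $(C,\theta)$-spread. Along a subsequence, $B$ is $(D,\theta)$-spread for some $kC\ls D\ls C'$, with $d\ls kC$ generators that satisfy
\begin{equation}\label{indep}
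u\cdot g\neq0\qquad\text{for all }u\in\bZ^d\text{ with }0<|u|\ls N^{\Psi_k(D)} .
\end{equation}
Moreover, for every $b$,
\begin{equation}\label{sameb}
\#\{a\in B:\ b(a)=b\}\ls M_{2D}(A).
\end{equation}
\end{lemma}

\begin{proof}
Concatenate the generators and pad the coordinate vectors with zeros. Then $B$ is $(D,\theta)$-spread with $D=kC$. If \eqref{indep} fails for some $u$, with $u_d\ne0$ say, then
\[
a=\sum_{j<d}(u_dx_{a,j}-u_jx_{a,d})\,\frac{g_j}{u_d}\qquad(a\in B).
\]
The new denominators divide the old ones, so \eqref{spread} persists. We have lowered $d$ by one and replaced $D$ by $D+\Psi_k(D)+1$. After at most $kC$ steps \eqref{indep} holds, and along a subsequence the number of steps is constant. The elements counted in \eqref{sameb} lie in the $2D$-progression generated by $g/b$.
\end{proof}

\subsection{Linear relations in a generic set}
Variance estimates involve two windows, so we take two copies of each integer. The \emph{points} over $a$ are the vectors $(a,1,0)$ and $(a,0,1)$. We write $\widehat B$ for the set of the $2|B|$ points over a set $B$.

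A \emph{relation} of a tuple $\bv=(v_1,\dots,v_k)$ of points is a non-zero $h\in\bZ^k$ with $\sum h_iv_i=0$, and its \emph{height} is $|h|$. Adding the last two coordinates shows that $\sum h_i=0$. A relation between distinct points has at least three non-zero entries. Let $\hgt(\bv)\in[1,\infty]$ be the least height of a relation of $\bv$. We call $\bv$ \emph{free} if $\hgt(\bv)>N^5$.

If deleting one point of $\bv$ leaves a free tuple, then
\begin{equation}\label{rankone}
\text{the relations of $\bv$ of height at most $N^2$ are multiples of a single one.}
\end{equation}
Otherwise we could eliminate that point and obtain a relation of height at most $2N^4$ between the others.

The next lemma is the main tool for both Theorems \ref{main1} and \ref{main2}. In it we write a $k$-tuple as $(z,R,z')$, where $R$ consists of the middle $k-2$ points.

\begin{lemma}\label{chain}
For $k\gs2$ and $\delta>0$ there is a $C_1=C_1(k,\delta)$ with the following property. Let $E(A)\ll N^{3-\delta}$ and let $G\subseteq A$ be $C_1$-generic. Then there is no sequence of probability measures $\nu$ on $\widehat G^k$ such that:
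\begin{itemize}
\item[(i)] each $(z,R,z')$ in the support consists of distinct points and is not free, while $(z,R)$ and $(R,z')$ are free;
\item[(ii)] the marginals satisfy $\nu(z,R)\ls N^{1-k+o(1)}$ and $\nu(R,z')\ls N^{1-k+o(1)}$ uniformly;
\item[(iii)] $\nu(\bv)\ls N^{1-k+o(1)}/\min(N,\hgt(\bv))$ uniformly.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume $\delta\ls1$. Put
\[
\eta=\frac{\delta}{4k},\qquad m=\lceil2/\eta\rceil,\qquad \ell=1+m(k-2),\qquad C_1=\max(\ell,10m+1).
\]
Suppose that $\nu$ exists. Two distinct points are free, so $k\gs3$.

We first remove the relations of small height. Let $S(\alpha)=\sum_{a\in A}e(a\alpha)$. If $h$ has at least three non-zero entries, then the number of solutions of $\sum h_ia_i=0$ in $A^k$ is
\[
\int_0^1\prod_{i\ls k}S(h_i\alpha)\,\mathrm d\alpha\ls N^{k-3}\|S\|_2\|S\|_4^2\ll N^{k-1-\delta/2}.
\]
So $\cO(N^{k-1-\delta/4})$ tuples of distinct points have $\hgt(\bv)\ls N^\eta$, and by (iii) their total mass is $o(1)$. After conditioning on the other tuples we still have (i) and (ii), and also
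\begin{equation}\label{atoms}
\nu(\bv)\ls N^{1-k-\eta+o(1)} .
\end{equation}

Now form a Markov chain $X=(z_0,R_1,z_1,\dots,R_m,z_m)$ in which $(z_{j-1},R_j,z_j)$ has law $\nu$ for odd $j$ and $(z_j,R_j,z_{j-1})$ has law $\nu$ for even $j$. At each step $(R_j,z_j)$ is sampled conditionally on $z_{j-1}$ alone. Let $\bH$ denote Shannon entropy in base $N$. A single point has entropy at most $1+o(1)$. Hence (ii) and \eqref{atoms} give
\[
\bH(z_0)\gs1-o(1),\quad \bH(R_j\mid z_{j-1})\gs k-2-o(1),\quad \bH(R_j,z_j\mid z_{j-1})\gs k-2+\eta-o(1).
\]
Let $Y=(z_0,R_1,\dots,R_m)$, a tuple of $\ell$ points. Conditioning can only lower entropy, so the Markov property yields
\begin{equation}\label{entropy}
\bH(Y)\gs\ell-o(1),\qquad \bH(X)\gs\ell+m\eta-o(1)\gs\ell+2-o(1).
\end{equation}
By \eqref{fewrel}, only $N^\ell\cdot\negl$ tuples in $\widehat G^\ell$ have a relation of height at most $N^{C_1}$. The first bound in \eqref{entropy} therefore shows that $\hgt(Y)>N^{C_1}$ with probability $1-o(1)$.

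We claim that $Y$ and $z_m$ determine $X$ whenever $\hgt(Y)>N^{C_1}$. By (i), each $(z_{j-1},R_j,z_j)$ has a relation of height at most $N^5$ that involves both $z_{j-1}$ and $z_j$. Write it as
\[
z_j=\beta_jz_{j-1}+\gamma_j\cdot R_j,\qquad \beta_j\in\bQ\setminus\{0\},\quad\gamma_j\in\bQ^{k-2}.
\]
The entries of a relation sum to zero, so $\gamma_j$ determines $\beta_j$. Repeated substitution expresses $z_m$ as a combination of the points of $Y$, in which $R_m$ has the coefficient vector $\gamma_m$. The numerators and the common denominator of the coefficients are at most $N^{5m}$. If two chains with the same $Y$ and $z_m$ gave different coefficients, then $Y$ would have a relation of height at most $2N^{10m}$, which is excluded. So the two chains have the same $\gamma_m$, hence the same $\beta_m$ and the same $z_{m-1}$. Repeating the argument with $z_{m-1},z_{m-2},\dots$ proves the claim.

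It follows that $\bH(X\mid Y,z_m)=o(1)$. Thus $\bH(X)\ls\ell+1+o(1)$, contrary to \eqref{entropy}.
\end{proof}

\section{Proof of Theorem \ref{main1}}

\subsection{Marked points}
Fix $U$ and put $s=\lambda(U)$. Let $f$ be the convolution, on $\bR/\bZ$, of $\one_{U/N}$ with the Fej\'er kernel of order $N^2$. This is a trigonometric polynomial of degree at most $N^2$, and for large $N$
\[
0\ls f\ls1,\qquad \widehat f(0)=\frac sN,\qquad \widehat f(h)\ll\frac1{N+|h|},\qquad \|f-\one_{U/N}\|_1\ll\frac{\log N}{N^2}.
\]
Let $\alpha,t_1,t_2$ be independent and uniform modulo $1$. For a point $v$ over $a$, put $f_v=f(a\alpha-t_\iota)$, where $\iota=1$ if $v=(a,1,0)$ and $\iota=2$ if $v=(a,0,1)$. Given $\alpha,t_1,t_2$, we \emph{mark} each $v\in\widehat A$ independently with probability $f_v$. Outside an event of probability $\cO(N^{-1}\log N)$, the marked points are exactly those with $a\alpha-t_\iota\in U/N$.

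A tuple $\bv$ of $k$ distinct points is marked with probability
\[
w(\bv)=\Big(\frac sN\Big)^k+\sum_{h\text{ a relation of }\bv}\ \prod_{i\ls k}\widehat f(h_i).
\]
So $w(\bv)=(s/N)^k$ when $\bv$ is free. If deleting one point leaves a free tuple, then \eqref{rankone} gives
\begin{equation}\label{weight}
w(\bv)\ll\frac{N^{1-k}\log N}{\min(N,\hgt(\bv))}.
\end{equation}

\begin{proposition}\label{hit}
For $k,C\in\bN$ and $\delta>0$ there is a $C_2=C_2(k,\delta,C)\gs C$ with the following property. Assume that
\[
E(A)\ll N^{3-\delta},\qquad M_{C_2}(A)\ll N^{1-c},\qquad 0<c\ls1,\qquad 0<\theta\ls\frac{c}{10k(kC+2)},
\]
and let $G\subseteq A$ be $C_2$-generic. Let $W_1,\dots,W_k$ be disjoint sets of points, each lying over $G$ or over a $(C,\theta)$-spread subset of $A$. Put $\sigma_i=s|W_i|/N$. Then
\[
\big|\bP(\text{every $W_i$ contains a marked point})-\sigma_1\cdots\sigma_k\big|\ls\sigma_1\cdots\sigma_k(\sigma_1+\dots+\sigma_k)+\negl .
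\]
\end{proposition}

\begin{proof}
Let $C_2$ be the largest of $\Psi_k(C'(k,C))$ and the numbers $C_1(l,\delta)$ with $2\ls l\ls k+1$. Passing to a subsequence, we may assume that $W_1,\dots,W_p$ lie over $G$ and that $W_{p+1},\dots,W_k$ lie over a set $B$ as in Lemma \ref{coord}. We call their elements $G$-points and $B$-points. For a $B$-point $v$ over $a$, write $b(v)=b(a)$. By \eqref{sameb}, only $\cO(N^{1-c+\theta})$ $B$-points have $b(v)\ls N^\theta$. We delete them, at a negligible cost.

A tuple of at most $k+1$ points of $W_1\cup\dots\cup W_k$ is \emph{admissible} if:
\begin{itemize}
\item the integers $a_1,\dots,a_j$ under its $G$-points satisfy no equation $\sum h_ia_i+u\cdot g=0$ with integer vectors $h\neq0$ and $u$ of norm at most $N^{\Psi_k(D)}$;
\item any two of its $B$-points $v,v'$ satisfy $\gcd(b(v),b(v'))\ls N^\theta$.
\end{itemize}
An admissible tuple consists of distinct points, its $G$-points form a free tuple, and its subtuples are admissible. For $l\ls k+1$, let $T(i_1,\dots,i_l)$ be the number of marked admissible tuples in $W_{i_1}\times\dots\times W_{i_l}$. Repeated indices are allowed here.

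\medskip
\noindent\textbf{Step 1: A cut-off function.}
Let $Q$ be the least common multiple of the $b(a)$, $a\in B$. Let $y$ be uniform on $(\bR/Q\bZ)^d$ and independent of $t=(t_1,t_2)$, and write $\bE^*$ for the expectation over $(y,t)$. For a $B$-point $v$ over $a$, put $f_v^*=f(x_a\cdot y-t_\iota)$. For $q\mid Q$, let $\Pi_q$ be the conditional expectation given $y\bmod q$ and $t$. It keeps the Fourier modes whose $y$-frequency lies in $q^{-1}\bZ^d$. So $\Pi_qf_v^*$ keeps the coefficients $\widehat f(h)$ for which $h$ is a multiple of $b(v)/\gcd(b(v),q)$.

For $i>p$ and $q\mid q'\mid Q$, define
\[
Z(i,q,q')=\sum_{v\in W_i,\ q'\mid b(v)}\Big(\Pi_qf_v^*-\frac sN\Big).
\]
The summands are orthogonal, because two distinct points have no non-zero frequency in common. The summand for $v$ has mean square
\[
\ll\sum_{j\gs1}\big(N+jb(v)/q\big)^{-2}\ll \frac{q}{Nb(v)}.
\]
By \eqref{sameb} and the divisor bound,
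\begin{equation}\label{Zvar}
\sum_{q'}\bE^*Z(i,q,q')^2\ll\frac qN\sum_{a\in B}\frac{\tau(b(a))}{b(a)}\ls qN^{-c+o(1)} .
\end{equation}
Now put
\[
\Gamma=\sum_{i>p}\ \sum_{\substack{q\mid q'\mid Q\\ q\ls N^{k\theta}}}q^d\,\Pi_1\big(Z(i,q,q')^2\big).
\]
This is a non-negative trigonometric polynomial in $y\bmod1$ and $t$. The function $Z(i,q,q')$ has period $q$ in each coordinate of $y$, so $\Pi_1$ averages its square over $q^d$ translates. Hence, pointwise,
\begin{equation}\label{Zsup}
Z(i,q,q')^2\ls\Gamma\qquad(q\ls N^{k\theta}).
\end{equation}
We have $(d+2)k\theta\ls c/10$. So \eqref{Zvar} gives $\bE^*\Gamma\ll N^{-3c/4}$, and the trivial bound $\sum_{q'}|Z(i,q,q')|\ls N^{1+o(1)}$ gives $\Gamma\ls N^3$ for large $N$. Our cut-off is the trigonometric polynomial
\[
\chi=\big(1-\Gamma/N^3\big)^{\lceil N^{3+c/2}\rceil}.
\]
It satisfies $0\ls\chi\ls1$ and $\bE^*(1-\chi)\ll N^{c/2}\,\bE^*\Gamma=\negl$. Where $\Gamma>N^{-c/4}$ we have $\chi\ls\exp(-N^{c/4})$. The $y$-frequencies of $\chi$ are integer vectors of norm at most $N^{D+6}$.

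We transfer $\chi$ to the original space by substituting $y=\alpha g$, which also turns $f_v^*$ into $f_v$. For this we take $\alpha$ uniform on $[0,Q']$, where $Q'$ is a common denominator of the entries of $g$. The law of the marked set does not change. Let $v_1,\dots,v_j$ be an admissible tuple of $G$-points, and let $u_1,\dots,u_n$ be any $B$-points, with $n\ls k+1$. Then
\begin{equation}\label{transfer}
\bE\big[\chi f_{v_1}\cdots f_{v_j}f_{u_1}\cdots f_{u_n}\big]=\Big(\frac sN\Big)^j\,\bE^*\big[\chi f^*_{u_1}\cdots f^*_{u_n}\big].
\end{equation}
To see this, expand in Fourier series. Each $\alpha$-frequency has the form $\sum h_ia_i+x\cdot g$, where $|h|\ls N^2$, $|x|\ls N^{D+7}$ and $x$ has denominator at most $N^{(k+1)D}$. After clearing this denominator, admissibility and \eqref{indep} show that the frequency vanishes only when $h=0$ and $x=0$. This proves \eqref{transfer}. In particular $\bE(1-\chi)=\negl$.

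\medskip
\noindent\textbf{Step 2: Adding one $B$-point.}
Let $u_1,\dots,u_n$ be any $B$-points, with $0\ls n\ls k$, and let $i>p$. Let $W'$ be the set of $v\in W_i$ with $\gcd(b(v),b(u_j))\ls N^\theta$ for all $j$. We claim that, uniformly in the $u_j$,
\begin{equation}\label{addone}
\sum_{v\in W'}\bE^*\big[\chi f^*_{u_1}\cdots f^*_{u_n}f_v^*\big]=(\sigma_i+\negl)\,\bE^*\big[\chi f^*_{u_1}\cdots f^*_{u_n}\big]+\cO\big(N\exp(-N^{c/4})\big).
\end{equation}

Let $L\ls N^{kD}$ be the least common multiple of the $b(u_j)$. The functions $\chi$ and $f_{u_j}^*$ depend only on $y\bmod L$ and $t$. So we may replace $f_v^*$ by $\Pi_Lf_v^*=\Pi_qf_v^*$, where $q=\gcd(b(v),L)$. Whether $v\in W'$ depends only on $q$, and $v\in W'$ implies $q\ls N^{k\theta}$. For each such $q$, M\"obius inversion gives
\[
\sum_{v\in W_i,\ \gcd(b(v),L)=q}\Big(\Pi_qf_v^*-\frac sN\Big)=\sum_{q':\ q\mid q'\mid L}\mu(q'/q)\,Z(i,q,q').
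\]
By \eqref{Zsup}, wherever $\Gamma\ls N^{-c/4}$ we have
\[
\sum_{v\in W'}\Pi_Lf_v^*=\frac{s|W'|}{N}+\cO\big(\tau(L)^2N^{-c/8}\big).
\]
By \eqref{gcd} this is $\sigma_i+\negl$. Elsewhere $\chi\ls\exp(-N^{c/4})$, and \eqref{addone} follows.

Now apply \eqref{transfer}, count the tuples of $G$-points by \eqref{fewrel}, and sum over the $B$-points one at a time by \eqref{addone}. We obtain
\begin{equation}\label{moments}
\bE\big[\chi\,T(i_1,\dots,i_l)\big]=\sigma_{i_1}\cdots\sigma_{i_l}+\negl\qquad(l\ls k+1).
\end{equation}

\medskip
\noindent\textbf{Step 3: Inadmissible tuples are rarely marked.}
Let $\cB$ be the event that some inadmissible tuple of at most $k+1$ distinct points of $W_1\cup\dots\cup W_k$ is marked. We show that $\bP(\cB)=\negl$.

A free tuple of $l$ points is marked with probability $(s/N)^l$, and two distinct points are free. By \eqref{gcd}, the pairs of $B$-points with a large common divisor therefore contribute $\negl$. By \eqref{fewrel}, so do the free inadmissible tuples of $G$-points.

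In the remaining case, for some $l\ls k+1$, there is a marked tuple of $l$ distinct $G$-points that is not free although all its proper subtuples are. Suppose that this event has probability $N^{-o(1)}$ along a subsequence. Condition on it, and let $\nu$ be the law of the first such tuple in some fixed order. Then $\nu(\bv)\ls N^{o(1)}w(\bv)$, and each marginal on $l-1$ coordinates is at most $N^{o(1)}(s/N)^{l-1}$. In view of \eqref{weight}, this contradicts Lemma \ref{chain}.

\medskip
\noindent\textbf{Step 4: The event $\cB$ carries few tuples.}
Put $T_l=T(1,\dots,l)$ and $T_0=1$. We show by induction that
\begin{equation}\label{ui}
\bE[\chi\,T_l\,\one_{\cB}]=\negl\qquad(0\ls l\ls k).
\end{equation}
The case $l=0$ follows from Step 3. For $l\gs1$ write $T_l=\sum_Rm(R)$. Here $R$ runs over the tuples counted by $T_{l-1}$, and $m(R)$ is the number of marked $z\in W_l$ for which $(R,z)$ is admissible. By induction, the terms with $m(R)\ls N^\zeta$ contribute $\negl$ to \eqref{ui} if $\zeta>0$ is small enough. It therefore suffices to prove that, for each fixed $\zeta>0$,
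\begin{equation}\label{cluster}
\bE\Big[\chi\sum_{R:\ m(R)>N^\zeta}m(R)\Big]=\negl .
\end{equation}

Suppose first that $l>p$. Expand $\bE[\chi\sum_Rm(R)^2]$ as a sum over $R$ and $z,z'\in W_l$, and apply \eqref{transfer}. For fixed $z,z'$, sum over the $B$-points of $R$ one at a time. This is allowed because \eqref{addone} requires nothing of the pair $z,z'$. We get
\[
\bE\Big[\chi\sum_Rm(R)^2\Big]\ll1+\sum_{z}\bE^*f_z^*+\sum_{z\ne z'}\bE^*[f_z^*f_{z'}^*]\ll1,
\]
which gives \eqref{cluster}.

Suppose now that $l\ls p$, so that only $G$-points occur. Among the ordered pairs $z\neq z'$ of points counted by $m(R)$, let $n(R)$ be the number for which $(z,R,z')$ is free, and let $n'(R)$ be the number of the others. Since $m(m-1)=n+n'$, the left side of \eqref{cluster} is at most
\[
2N^{-\zeta}\,\bE\sum_Rn(R)+2\,\bE\sum_{R:\ m(R)\gs1}\frac{n'(R)}{m(R)} .
\]
The first expectation is $\cO(1)$, as it counts free tuples. The second is the total mass of the measure
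\[
\widetilde\nu(z,R,z')=\bE\Big[\frac{\one\{z,R,z'\text{ are marked}\}}{m(R)}\Big].
\]
Here $(z,R,z')$ ranges over the non-free tuples with $R\in W_1\times\dots\times W_{l-1}$ and $z\ne z'$ in $W_l$ for which $(R,z)$ and $(R,z')$ are admissible. We have $\widetilde\nu\ls w$. Because of the division by $m(R)$, the marginals on $(z,R)$ and on $(R,z')$ are at most $(s/N)^l$. If the total mass were not negligible, then along a subsequence the normalised measure would contradict Lemma \ref{chain}, again by \eqref{weight}. This proves \eqref{cluster}, and with it \eqref{ui}.

\medskip
\noindent\textbf{Step 5: Conclusion.}
Let $X_i$ be the number of marked points in $W_i$. Outside $\cB$ we have $T_k=X_1\cdots X_k$ and $T(1,\dots,k,i)=(X_i-1)T_k$. Hence, outside $\cB$,
\[
T_k-\sum_{i\ls k}T(1,\dots,k,i)\ls\one\{X_1,\dots,X_k\gs1\}\ls T_k .
\]
Multiply by $\chi\one_{\cB^c}$ and take expectations. Since $\bE(1-\chi\one_{\cB^c})=\negl$, the proposition follows from \eqref{moments} and \eqref{ui}.
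\end{proof}

\subsection{Proof of Theorem \ref{main1}}
It is enough to prove the theorem with $\cO_U(\eps)$ in place of $\eps$. We may assume $c,\eps\ls1$. Choose $K\gs 1$ with $\sum_{j\gs K}s^j/j!\ls\eps$. Let $\Phi(C)=\max_{k\ls2K}C_2(k,\delta,C)$, and let $C^*=C^*(\eps,\Phi)$ be given by Lemma \ref{decomp}. The constant in the theorem is $\max_{C\ls C^*}\Phi(C)$, which does not depend on $c$. Put $\theta=c/(20K(2KC^*+2))$.

We claim that for all large $N$,
\begin{equation}\label{tail}
\lambda\big\{\alpha\in[0,1]:\ |V(U,N)-e^{-s}|>(8s+4)\eps\big\}\ls(\log N)^{-2}.
\end{equation}
Suppose that this fails for infinitely many $N$. Along these $N$, apply Lemma \ref{decomp} to $A=\cA_N$ with the uniform measure. Cut $G$ and the $B_i$ further into sets $A_1,\dots,A_m$ of size at most $N/(\log N)^3$, with $m\ls N^{o(1)}$. Let $s'=s|A\setminus J|/N$, so that $0\ls s-s'\ls4\eps s$.

For $\iota=1,2$, let $Y_\iota$ be the number of $i$ for which the $\iota$-th copy of $A_i$ contains a marked point. For $j\ls K$, both $\bE\binom{Y_1}{j}$ and $\bE\binom{Y_1}{j}\binom{Y_2}{j}$ are sums of at most $N^{o(1)}$ probabilities of the kind treated in Proposition \ref{hit}. The negligible error there is uniform, because we may apply the proposition to the worst choice of sets for each $N$. Every $\sigma_i$ is $\cO((\log N)^{-3})$, so
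\[
\bE\binom{Y_1}{j}=\frac{s'^j}{j!}+\cO\big((\log N)^{-3}\big),\qquad
\bE\binom{Y_1}{j}\binom{Y_2}{j}=\Big(\frac{s'^j}{j!}\Big)^2+\cO\big((\log N)^{-3}\big).
\]
Given $\alpha$, the variables $Y_1$ and $Y_2$ are independent and identically distributed. Therefore
\[
\int_0^1\bigg(\bE\Big[\binom{Y_1}{j}\,\Big|\,\alpha\Big]-\frac{s'^j}{j!}\bigg)^2\mathrm d\alpha\ll(\log N)^{-3}.
\]
By the Bonferroni inequalities,
\[
\Big|\one\{Y_1=0\}-\sum_{j<K}(-1)^j\binom{Y_1}{j}\Big|\ls\binom{Y_1}{K}.
\]
Chebyshev's inequality now gives $|\bP(Y_1=0\mid\alpha)-e^{-s'}|\ls3\eps$ outside a set of $\alpha$ of measure $\cO((\log N)^{-3})$.

By Markov's inequality, outside a further set of measure $\cO(N^{-1}\log N)$, replacing the marked points by the points that lie in the window changes this conditional probability by at most $\eps$. Restoring $J$ changes it by at most $4\eps s$, and $|e^{-s'}-e^{-s}|\ls4\eps s$. So \eqref{tail} holds for all large $N$ in our subsequence. This contradiction proves the claim.

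By the Borel--Cantelli lemma, for almost all $\alpha$ we have $|V(U,N_j)-e^{-s}|\ls(8s+4)\eps$ for all large $j$, where $N_j=\lfloor(1+\eps)^j\rfloor$. For large $j$ and $N_j\ls N\ls N_{j+1}$,
\[
|V(U,N)-V(U,N_j)|\ls N_j\,\lambda\big((U/N)\triangle(U/N_j)\big)+(N-N_j)\frac sN=\cO_U(\eps).
\]
The theorem follows. \qed

\section{Proof of Theorem \ref{main2}}

Let $S_k(H)$ be the number of pairs $(\bv,h)$ in which $\bv$ is a $k$-tuple of distinct points of $\widehat A$ and $h$ is a relation of $\bv$ of height at most $H$. We call such pairs \emph{solutions}.

\begin{proposition}\label{count}
For $k\gs2$ and $\delta>0$ there is a $C$ with the following property. If $N\gs C$, $E(A)\ls N^{3-\delta}$ and $M_C(A)\ls N^{2/C}$, then $S_k(N^{1+1/C})\ls N^{k-1/C}$.
\end{proposition}

\begin{proof}
Otherwise there is a sequence of sets $A$ with $N\to\infty$ and $E(A)\ls N^{3-\delta}$ such that
\begin{equation}\label{sparse}
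M_C(A)=N^{o(1)}\qquad\text{for every fixed }C,
\end{equation}
and $S_k(H)\gs N^{k-o(1)}$ for some $H=N^{1+o(1)}$. Take the least $k$ for which this last bound holds, for some such $H$, along some subsequence. Then $k\gs3$ and $S_{k-1}(2H)=N^{k-1}\cdot\negl$.

Fix a position $i$ and a tuple $\bu$ of distinct points in the other $k-1$ positions. Let $r(\bu)$ be the number of relations of $\bu$ of height at most $2H$. We claim that $\bu$ occurs in at most $N^{1+o(1)}(1+r(\bu))$ solutions. For $h_i=0$ there are at most $2N$ choices of $v_i$. For each $h_i\ne0$, the integer under $v_i$ lies in the $k$-progression generated by the numbers $a/h_i$, where $a$ runs over the integers under $\bu$. By \eqref{sparse} this leaves $N^{o(1)}$ choices of $v_i$. Once $v_i$ and $h_i$ are fixed, two different choices of $h$ differ by a relation of $\bu$ of height at most $2H$. This proves the claim.

The solutions that contain some $\bu$ with $r(\bu)\gs1$ therefore number at most $N^{1+o(1)}S_{k-1}(2H)=N^k\cdot\negl$. We discard them. This leaves a family $\cS$ of $N^{k-o(1)}$ solutions, in which every $h_i$ is non-zero and each $(k-1)$-tuple occurs at most $N^{1+o(1)}$ times. Consequently:
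\begin{itemize}
\item[$(*)$] If $j<k$ and a condition on $j$ of the points holds for only $N^j\cdot\negl$ tuples, then it holds for a negligible proportion of $\cS$.
\end{itemize}
All of this remains true for any subfamily of size $N^{k-o(1)}$.

Apply Lemma \ref{decomp} with
\[
\eps=\frac1{8k},\qquad\theta=\frac1{10k^2},\qquad\Phi(C)=\max\big(C_1(k,\delta),\Psi_k(C'(k,C))\big).
\]
For $\rho$ we take the law of the integer under a random point of a random member of $\cS$. At least half of the solutions in $\cS$ avoid $J$. There are $N^{o(1)}$ parts, so we may pass to a subfamily in which each $v_i$ lies over a fixed part. Apply Lemma \ref{coord} to the union $B$ of the spread parts that occur. Along a subsequence, one of the following three cases holds.

\smallskip
\emph{Case 1: all the points lie over $G$.} By \eqref{fewrel} and $(*)$ we may assume that all proper subtuples are free. By \eqref{rankone}, a tuple $\bv$ then occurs in at most $2H/\hgt(\bv)$ solutions. So the law of $\bv$ under the uniform measure on $\cS$ satisfies (i)--(iii) of Lemma \ref{chain}, which is impossible.

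\smallskip
\emph{Case 2: some but not all of the points lie over $G$.} In the equation $\sum h_ia_i=0$, substitute $a_i=x_{a_i}\cdot g$ for the $a_i\in B$ and clear denominators. The remaining $a_i$ then satisfy an equation as in \eqref{fewrel}, with coefficients at most $N^{\Psi_k(D)}$. This holds throughout $\cS$, contrary to $(*)$.

\smallskip
\emph{Case 3: all the points lie over $B$.} Write $b_i=b(a_i)$. By \eqref{sameb}, \eqref{sparse}, \eqref{gcd} and $(*)$, we may assume that $b_i>N^{1-\theta}$ and $\gcd(b_i,b_j)\ls N^\theta$ for all $i\ne j$. By \eqref{indep} we have $\sum h_ix_{a_i}=0$. So the denominator of $h_ix_{a_i}$ divides the least common multiple $L_i$ of the other $b_j$. With $q_i=\gcd(b_i,L_i)\ls N^{k\theta}$, this means that
\[
h_i=n_ib_i/q_i\qquad\text{for some integers }1\ls|n_i|\ls N^{(k+1)\theta+o(1)}.
\]
Since $\sum h_i=0$, the points $v_1,\dots,v_{k-1}$ and the numbers $n_i,q_i$ determine $b_k$ and $h$. They leave $N^{o(1)}$ choices of $v_k$, by \eqref{sameb} and \eqref{sparse}. Hence
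\[
|\cS|\ls N^{k-1+k(2k+1)\theta+o(1)}\ls N^{k-1/2},
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $C$ be given by Proposition \ref{count} for $2k$ and $\delta/2$. Then the proposition applies to $A=\cA_N$ for large $N$. Let $f\in C_c^\infty(\bR^{k-1})$. By Poisson summation, for large $N$,
\[
R_k(f,N)=\frac1{N^k}\sum_{\substack{i_1,\dots,i_k\ls N\\ \text{distinct}}}\ \sum_{h\in\bZ^{k-1}}\widehat f\Big(\frac hN\Big)\,e\Big(\alpha\sum_{j<k}h_j(a_{i_1}-a_{i_{j+1}})\Big).
\]
The terms with $h=0$ give $\int f+\cO(1/N)$. By the rapid decay of $\widehat f$, those with $|h|>N^{1+1/C}/k$ give $\cO(1/N)$. The mean square of the rest is $\cO(N^{-2k})$ times the number of pairs of terms with equal frequencies. Represent the integers in the first term by points $(a,1,0)$ and those in the second by points $(a,0,1)$. In each term the coefficients of the $a_i$ sum to zero, so the pair becomes a solution counted by $S_{2k}(N^{1+1/C})$. Therefore
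\[
\int_0^1\Big|R_k(f,N)-\int f\Big|^2\mathrm d\alpha\ll N^{-1/C}.
\]

This is summable along $N_j=j^{2C}$. So for almost all $\alpha$ we have $R_k(f,N_j)\to\int f$ for all $f$ in a given countable family of smooth functions, and then for all $f\in C_c(\bR^{k-1})$ by approximation from above and below.

Finally, let $f\gs0$ be in $C_c(\bR^{k-1})$. Choose non-negative $f^\pm\in C_c(\bR^{k-1})$, with integrals as close to $\int f$ as we wish, such that $f^-(x)\ls f(ux)\ls f^+(x)$ for all $u$ near $1$. For large $j$ and $N_j\ls N\ls N_{j+1}$,
\[
\frac{N_j}{N}R_k(f^-,N_j)\ls R_k(f,N)\ls\frac{N_{j+1}}{N}R_k(f^+,N_{j+1}).
\]
Since $N_{j+1}/N_j\to1$, the theorem follows.
\end{proof}

\section{Proof of Theorems \ref{thm-gaps} and \ref{thm-corr} and of the corollaries}

\begin{proof}[Proof of Corollary \ref{dich}]
If (ii) fails, then for every $C$ there is a $c>0$ with $M_C(\cA_N)\ll N^{1-c}$. Apply Theorem \ref{main1} for all rational $\eps>0$ and all $U$ with rational endpoints. The inequality $|V(U,N)-V(U',N)|\ls\lambda(U\triangle U')$ extends the conclusion to all $U$.
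\end{proof}

The link with the energies is the following. If $B\subseteq\cA_N$ lies in a $C$-progression, then the sums of $r$ of its elements take at most $(3rN^C)^C$ values. By the Cauchy--Schwarz inequality,
\begin{equation}\label{cs}
|B|^{2r}\ll_{r,C}N^{C^2}E_r(B).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-gaps}]
Take $K=2$ and the corresponding $r$. H\"older's inequality, applied to the moments of $\sum_{n\ls N}e(a_n\alpha)$, gives
\[
E(\cA_N)\ls N^{(r-2)/(r-1)}E_r(\cA_N)^{1/(r-1)}\ll N^{3-1/(r-1)}.
\]
Given $C$, take instead $K=C^2+1$ and the corresponding $r$. Then \eqref{cs} gives $M_C(\cA_N)\ll N^{1-1/(2r)}$. So Corollary \ref{dich} applies, and its case (ii) is excluded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-corr}]
Let $C=C(1,k)\gs2$ be as in Theorem \ref{main2}, and put $r=C^3$. Then $E(\cA_N)\ls E_r(\cA_N)^{2/r}\ll N^2$. By \eqref{hered} and \eqref{cs}, $M_C(\cA_N)\ll N^{C^2/r}=N^{1/C}$.
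\end{proof}

In the next two proofs we may discard finitely many terms of the sequence, since this changes $V(U,N)$ by $o(1)$.

\begin{proof}[Proof of Corollary \ref{poly}]
Let $P$ have degree $d\gs 2$. Hua's inequality \cite{hua} states that
\[
\int_0^1\Big|\sum_{n\ls X}e(\alpha P(n))\Big|^{2^j}\mathrm d\alpha\ls X^{2^j-j+o(1)}\qquad(1\ls j\ls d).
\]
Put $a_n=P(m_n)$ and $X=m_N=N^{1+o(1)}$. The case $j=2$ gives $E(\cA_N)\ll N^{5/2}$. If $d>C^2$, then the case $j=d$ and \eqref{cs} give $M_C(\cA_N)\ll N^{1-c}$ for some $c>0$. By \eqref{gaps}, for $0<\eta<s$,
\[
\frac{V([0,s],N)-V([0,s+\eta],N)}{\eta}\ls\mathcal G(s,N)\ls\frac{V([0,s-\eta],N)-V([0,s],N)}{\eta}.
\]
Fix $\eta<\min(s,\eps/2)$, and apply Theorem \ref{main1} to these three intervals with $\delta=1/2$ and accuracy $\eps\eta/4$. The required $C$ depends only on $s$ and $\eps$, and we take $d_0=C^2+1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{convex}]
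Bradshaw, Hanson and Rudnev \cite{bhr} proved the following. If a sequence of $N$ real numbers and its differences of orders $1,\dots,j$ are strictly increasing, then the set $B$ of its terms satisfies $E_r(B)\ll_j N^{2r-j+1}$ for $r=2^j$. For each $j$, this applies to $\cA_N$ after removing a bounded number of terms. Their removal changes $E_r(\cA_N)^{1/(2r)}$ by $\cO_j(1)$. So the hypothesis of Theorem \ref{thm-gaps} holds.
\end{proof}

\section{Proof of Theorem \ref{thm-kakeya}}\label{sec-kakeya}

Suppose that \eqref{kak} fails. After decreasing $\eta$ and adding elements if necessary, we find $0<\eta<1/3$, integers $D_j\to\infty$ and sets $K_j\subseteq\bN$ of size $\kappa_j=\lfloor D_j^{1-2\eta}\rfloor$ with the following property. The set $K_j$ contains a progression of length $L_j=\lceil D_j^\eta\rceil$ of each common difference $d\ls D_j$. We may assume that $\kappa_{j+1}\gs2\kappa_j$.

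We build $\cA$ by listing blocks $\Lambda_1X_1,\Lambda_2X_2,\dots$, where the $\Lambda_i$ are large positive integers. Stage $j$ consists of $\kappa_j^2$ blocks with $X_i=\{1\}$, followed by $\kappa_j$ blocks with $X_i=K_j$. At the end of stage $j$ there are $N_j\asymp\kappa_j^2$ terms. We require $\Lambda_i$ to exceed $2i$ times every earlier term.

Fix $r$. The first $r$ blocks change $E_r(\cA_N)^{1/(2r)}$ by $\cO_r(1)$, so we ignore them. An equation between two sums of $r$ of the remaining terms must hold separately in each block, by the choice of the $\Lambda_i$. The energy is therefore the $2r$-th absolute moment of a sum of independent centred random variables, namely the exponential sums over the blocks, each evaluated at its own uniform variable. Let block $i$ have $n_i$ terms in $\cA_N$. Its exponential sum has variance $n_i$ and modulus at most $n_i$, and $n_i\ls\sqrt N$. Rosenthal's inequality gives
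\[
E_r(\cA_N)\ll_r N^r+\sum_in_i^{2r-1}\ll N^r .
\]

Now put $\psi_j=1/(N_jL_j)\asymp D_j^{-2+3\eta}$ and
\[
\Omega_j=\{\beta\in\bR/\bZ:\ \|d\beta\|\ls\psi_j\text{ for some }1\ls d\ls D_j\}.
\]
This set contains the intervals of radius $\psi_j/D_j$ about the reduced fractions with denominator at most $D_j$. For large $j$ these intervals are disjoint, because $\psi_j=o(1/D_j)$. Hence $\lambda(\Omega_j)\gg D_j\psi_j$, and so $\kappa_j\lambda(\Omega_j)\gg D_j^\eta\to\infty$.

For a fixed measurable set $F\subseteq[0,1]$, the measure of $\{\alpha\in F:\Lambda\alpha\in\Omega_j\}$ tends to $\lambda(F)\lambda(\Omega_j)$ as $\Lambda\to\infty$. We may therefore choose the $\Lambda_i$ successively so that, for all $\alpha$ outside a set of measure $o(1)$ as $j\to\infty$, one of the last $\kappa_j$ blocks of stage $j$ has $\Lambda_i\alpha\in\Omega_j$. Almost every $\alpha$ then has this property for infinitely many $j$.

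For such $\alpha$ and $j$, some $L_j$ of the first $N_j$ points $a_n\alpha$ lie in an interval of length $1/N_j$. If $f\gs\one_{[-1,1]^{k-1}}$ and $k>2/\eta$, it follows that $R_k(f,N_j)\gg L_j^k/N_j\to\infty$ along these $j$. \qed

\begin{rmk}
The energy bound above holds for any sets $K_j$ of size $\kappa_j$. Take $K_j=\{1,\dots,\kappa_j\}$ and $f\gs\one_{[-1,1]^{k-1}}$, and let $\Lambda_iK_j$ be one of the blocks. On the set where $\|\Lambda_i\alpha\|\ls1/(N_j\kappa_j)$, which has measure $\asymp N_j^{-3/2}$, we have $R_k(f,N_j)\gg N_j^{k/2-1}$. So the mean of $R_k(f,N)$ is unbounded for every $k\gs6$, although Theorem \ref{thm-gaps} applies to this sequence.
\end{rmk}

\end{document}
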